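\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}

\title{Inverse dynamics and the Derrida--Hilhorst singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Derrida and Hilhorst on the Lyapunov exponent of the transfer matrices of the random field Ising chain at strong coupling. We obtain the singular term for every value of the exponent $\alpha>0$, with an explicit amplitude and with no regularity assumption on the law of the disorder. We also find the oscillating terms attached to complex exponents, and extend the main asymptotics to matrices of any size. The proof pairs the random dynamics defined by the matrices with the inverse dynamics: up to a polynomial and a small error, the Lyapunov exponent is one explicit integral against their two unperturbed stationary measures.
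\end{abstract}

\section{Introduction.}

The subject of this paper is the top Lyapunov exponent of a product of independent copies of the matrix
\begin{equation}\label{eq:DH}
\begin{pmatrix} 1 & \eps \\ \eps Z & Z \end{pmatrix},
\end{equation}
where $Z>0$ is random and $\eps>0$ is small. We write $t=\eps^2$ and denote the exponent by $L(t)$. Up to an explicit additive term, it is the free energy of the Ising chain with coupling $J$ in an i.i.d.\ field $h$, where $\eps=e^{-2J}$ and $Z=e^{-2h}$. Precise definitions are in Section~\ref{def}.

Suppose that $Z$ is not identically $1$ and that $\E Z^{\alpha}=1$ for some $\alpha>0$. In 1983 Derrida and Hilhorst~\cite{DH} predicted that $L(t)$ has a Taylor expansion at $t=0$ only in the degrees below $\alpha$, and that the next term is a nonzero multiple of $t^{\alpha}$. A logarithm should appear when $\alpha$ is an integer, and the amplitude may oscillate when $\log Z$ lives on a lattice. The prediction was supported by exactly solvable cases~\cite{DH,NL}; a mathematical formulation can be found in~\cite{Hav}.

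Genovese, Giacomin and Greenblatt~\cite{GGG} proved it for $0<\alpha<1$, when $Z$ has a $C^1$ density with compact support in $(0,\infty)$. For general $\alpha$, Havret~\cite{Hav} established the Taylor part and gave bounds on the remainder, but not its asymptotics. Comets, Giacomin and Greenblatt~\cite{CGG} analysed a diffusion limit of the model, in which the exponent is given by Bessel functions. To our knowledge, the conjecture has remained open for $\alpha\ge1$, and for discrete laws beyond the solvable examples.

The method of~\cite{DH,GGG} is to glue an approximate stationary measure from two limiting ones, which live at different scales. We use instead the idea of Gordenko~\cite{Gor}, who treats a random dynamical system on the line jointly with the system of inverse maps. There, a stationary measure of the inverse system, integrated against the indicator of a half-line, gives a harmonic function for the forward system (compare~\cite{Sie,DKNP}). Here we integrate a logarithm in place of the indicator. As $t\to0$, the forward and the inverse systems converge, in different coordinates, to two affine systems, each with a stationary probability measure. Pairing these two measures captures the whole singularity.

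\subsection{Main results}

We allow the more general matrices
\begin{equation}\label{eq:ABZ}
M=\begin{pmatrix} 1 & \eps A \\ \eps B & Z \end{pmatrix},
\end{equation}
where $(A,B,Z)$ has an arbitrary joint law on $(0,\infty)^3$; this includes chains with random couplings. Throughout this subsection, $Z\not\equiv1$ and $\E Z^\alpha=1$ with $\alpha>0$. Let $X$ and $Y$ be independent of each other and of $(A,B,Z)$, and solve the equations in law
\[
X\overset{d}{=}B+ZX,\qquad Y\overset{d}{=}A+ZY.
\]
Put $m=\E[Z^\alpha\log Z]>0$ and
\[
g(z)=\E\big[(B+ZX)^z-(ZX)^z\big],\qquad
\hat g(z)=\E\big[(A+ZY)^z-(ZY)^z\big].
\]
We say that $\log Z$ is \emph{lattice} if it takes values in $\lambda\bbZ$ for some $\lambda>0$. The largest such $\lambda$ is its \emph{span}.

Our first result is the conjecture itself.

\begin{Th}\label{th:DH}
Assume that $\E(A^\alpha+B^\alpha)<\infty$, that $m<\infty$, and that $\log Z$ is not lattice. Then
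\[
C_*=\frac{g(\alpha)\,\hat g(\alpha)}{\alpha m}
\]
is finite and positive, and there are real numbers $\ell_k$ such that, as $t\to0$,
\begin{equation}\label{eq:main}
L(t)=\sum_{1\le k<\alpha}\ell_kt^k+(1+o(1))\cdot
\begin{cases}
\dfrac{\pi C_*}{\sin\pi\alpha}\;t^\alpha, & \alpha\notin\bbN,\\[3mm]
(-1)^{\alpha+1}C_*\;t^\alpha\log\dfrac1t, & \alpha\in\bbN.
\end{cases}
\end{equation}
\end{Th}

For the matrices~\eqref{eq:DH} we have $X=Z_1+Z_1Z_2+\dots$, with $Z_i$ independent copies of $Z$, and
\[
C_*=\frac{\big(\E[(1+X)^\alpha-X^\alpha]\big)^2}{\alpha\,\E[Z^\alpha\log Z]}.
\]
For instance, if $\E Z=1$, then $L(t)\sim t\log(1/t)/\E[Z\log Z]$. The square of a Kesten--Goldie constant appears in a similar way in the work of Enriquez, Sabot and Zindy~\cite{ESZ} on random walks in a random environment.

The second result goes past the leading term and covers lattice and non-lattice laws alike, at the price of slightly more moments. Each root of the equation $\E Z^s=1$ in a certain strip contributes its own power $t^s$. Such complex exponents, and the use of the Mellin transform to find them, go back to the physics papers~\cite{DH,CLNP}. Set
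\[
\sigma_*=\min(2\alpha,\alpha+1).
\]

\begin{Th}\label{th:full}
Assume that $\E(A+B+Z)^\gamma<\infty$ for some $\gamma\in(\alpha,\sigma_*]$. Then $g$ and $\hat g$ are holomorphic for $0<\re z<\gamma$. For almost every $\sigma\in(\alpha,\gamma)$ there is a polynomial $Q$ such that, as $t\to0$,
\begin{equation}\label{eq:full}
L(t)=Q(t)-\sum_{s}\,\Res_{z=s}\left[\frac{\pi\,t^z}{z\sin\pi z}\cdot\frac{g(z)\,\hat g(z)}{1-\E Z^z}\right]+O(t^\sigma).
\end{equation}
The sum runs over the roots of $\E Z^s=1$ with $\alpha\le\re s<\sigma$. It is the limit of the sums over $|\im s|<T_j$, for a sequence $T_j\to\infty$ that does not depend on $t$.
\end{Th}

\begin{cor}\label{cor}
Under the assumptions of Theorem~\ref{th:full}, let $\alpha\notin\bbN$. In each of the following two cases there are a polynomial $Q$ and $\eta>0$ with
\[
L(t)=Q(t)+t^\alpha H(\log t)+O(t^{\alpha+\eta}).
\]
\begin{enumerate}
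\item The law of $Z$ has a density. Then $H\equiv\pi C_*/\sin\pi\alpha$.
\item $\log Z$ is lattice with span $\lambda$. Then $H$ is the analytic periodic function
\[
H(y)=\sum_{k\in\bbZ}\frac{\pi\,g(s_k)\,\hat g(s_k)}{m\,s_k\sin\pi s_k}\,e^{2\pi iky/\lambda},
\qquad s_k=\alpha+\frac{2\pi ik}{\lambda}.
\]
\end{enumerate}
\end{cor}

The function $H$ need not be constant, even for a two-valued field: see Section~\ref{example}. Table~\ref{t:cases} collects the leading singular terms; its last line follows from~\eqref{eq:full}, where $s=\alpha$ is then a double pole.

\begin{table}[!h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
no. & $\alpha$ & $\log Z$ & Leading singular term \\
\hline
1 & not an integer & not lattice & $\pi C_*\,t^\alpha/\sin\pi\alpha$ \\
\hline
2 & an integer & not lattice & $(-1)^{\alpha+1}C_*\,t^\alpha\log(1/t)$ \\
\hline
3 & not an integer & lattice & $t^\alpha H(\log t)$ \\
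\hline
4 & an integer & lattice & $(-1)^{\alpha+1}C_*\,t^\alpha\log(1/t)$ \\
\hline
\end{tabular}
\caption{The singularity of $L$ at $t=0$}\label{t:cases}
\end{table}

Both theorems come from a comparison between $L$ and an explicit integral (Theorem~\ref{th:comp}). That comparison holds for matrices of any size, and so does the expansion~\eqref{eq:main}, under Kesten's tail asymptotics (Theorem~\ref{th:dim}).

\subsection{Plan of the paper}

Section~\ref{def} sets up the two dynamics in any dimension and states Theorems~\ref{th:comp} and~\ref{th:dim}. Section~\ref{delta} studies finite-volume approximations $\Delta_n$ of the exponent, and Section~\ref{comp} deduces the comparison theorem from them. Theorems~\ref{th:DH} and~\ref{th:dim} are proved in Section~\ref{leading}, and Theorem~\ref{th:full} with its corollary in Section~\ref{mellin}. Section~\ref{example} contains the example with an oscillating amplitude.

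\section{Definitions and notation.}\label{def}

Fix $d\ge1$. Let $(a_n,b_n,Z_n)_{n\in\bbZ}$ be i.i.d., where $a_n,b_n\in(0,\infty)^d$ and $Z_n$ is a $d\times d$ matrix with nonnegative entries. We call the $n$th triple \emph{step $n$}, and put
\[
M_n=\begin{pmatrix} 1 & \eps a_n^{T} \\ \eps b_n & Z_n \end{pmatrix},
\qquad
L(t)=\lim_{n\to\infty}\frac1n\log\|M_n\cdots M_1\|,\qquad t=\eps^2.
\]
We use Euclidean norms and the associated operator norms. For $d=1$ these are the matrices~\eqref{eq:ABZ}, with $a=A$ and $b=B$.

\begin{definition}
The system satisfies the \emph{moment condition of order $\alpha>0$} if $\E(|a_1|+|b_1|+\|Z_1\|)^\alpha<\infty$, and for every $\beta\in(0,\alpha)$ there is $n$ with $\E\|Z_n\cdots Z_1\|^\beta<1$.
\end{definition}

We assume this condition from now on. It ensures that the limit $L(t)$ exists almost surely and is not random~\cite{FK}. It holds under the assumptions of Theorems~\ref{th:DH} and~\ref{th:full}, since $\beta\mapsto\E Z^\beta$ is strictly convex and equals $1$ at $0$ and at $\alpha$. The letters $c,C$ denote positive constants that may change from line to line and never depend on $n$ or $t$.

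A matrix with entries $(a,b,Z)$ acts on the directions of the columns $(1,\eps x)$ and of the rows $(1,\eps y)$ by the maps
\[
f(x)=\frac{b+Zx}{1+t\la a,x\ra},\qquad
\hat f(y)=\frac{a+Z^Ty}{1+t\la b,y\ra}.
\]
The maps $f$ form the \emph{forward} dynamics, and the maps $\hat f$ the \emph{inverse} one. Indeed, for $d=1$ and an invertible matrix, $\hat f$ is $f^{-1}$ written in the coordinate $y=-1/(tx)$. In any dimension
\[
(1+t\la a,x\ra)\,(1+t\la f(x),y\ra)=(1+t\la b,y\ra)\,(1+t\la x,\hat f(y)\ra).
\]
So if $y$ is drawn from a stationary measure of the inverse dynamics, then $\E\log(1+t\la x,y\ra)$ is harmonic in $x$ for the forward dynamics, up to the growth cocycle and a constant. This is the counterpart of the harmonic functions of~\cite{Gor}. We will use it with the stationary measures at $t=0$, that is, with
\[
X_n=\sum_{i\le n}Z_n\cdots Z_{i+1}b_i,\qquad
Y_n=\sum_{j>n}(Z_{j-1}\cdots Z_{n+1})^Ta_j.
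\]
These satisfy $X_n=b_n+Z_nX_{n-1}$ and $Y_{n-1}=a_n+Z_n^TY_n$. The vector $X_n$ depends on the steps up to $n$, and $Y_n$ on the later steps.

\begin{Lem}\label{l:mom}
For $0<\beta<\alpha$ we have $\E\|Z_n\cdots Z_1\|^\beta\le Ce^{-cn}$, and $\E|X_0|^\beta$, $\E|Y_0|^\beta$ are finite.
\end{Lem}

\begin{proof}
The first claim follows from submultiplicativity and independence. It shows that the $\beta$th moments of the terms of both series decay exponentially. We conclude by Minkowski's inequality if $\beta\ge1$, and by subadditivity of $x^\beta$ if $\beta<1$.
\end{proof}

\begin{notation}
Write $X=X_{-1}$, $(a,b,Z)=(a_0,b_0,Z_0)$ and $Y=Y_0$; these three objects are independent. Put
\[
u=\la X_{-1},Y_{-1}\ra=\la a,X\ra+\la ZX,Y\ra,\qquad \delta=\la b,Y\ra,
\]
\begin{equation}\label{eq:Lambda}
\Lambda(t)=\E\log\frac{1+t(u+\delta)}{1+tu}.
\end{equation}
\end{notation}

Both $u$ and $\delta$ are scalar products of independent vectors, so they have finite moments of all orders $\beta\in(0,\alpha)$. The numerator in~\eqref{eq:Lambda} is the matrix $M_0$ paired with the row $(1,\eps Y)$ and the column $(1,\eps X)$. The denominator has the law of the same pairing without the matrix.

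We can now state the comparison theorem, and the extension of Theorem~\ref{th:DH} to any dimension.

\begin{Th}\label{th:comp}
Under the moment condition of order $\alpha$, there is a polynomial $Q$, divisible by $t^3$, such that for every $\sigma<\sigma_*$
\[
L(t)=\Lambda(t)+Q(t)+O(t^\sigma),\qquad t\to0.
\]
\end{Th}

\begin{Th}\label{th:dim}
Assume in addition that the limit
\begin{equation}\label{eq:K}
r(x)=\lim_{s\to\infty}s^\alpha\,\Pb(\la x,Y\ra>s)
\end{equation}
exists and is finite for all $x\in[0,\infty)^d$, and is positive for $x\in(0,\infty)^d$. Then~\eqref{eq:main} holds with
\[
C_*=\E\big[r(b+ZX)-r(ZX)\big]\in(0,\infty).
\]
\end{Th}

Hypothesis~\eqref{eq:K} is the conclusion of Kesten's theorem on random difference equations. For $d\ge2$, see~\cite{Kes} and~\cite[Chapter~4]{BDM} for the moment and non-arithmeticity conditions that imply it. For $d=1$ we use the following form of that theorem.

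\begin{pro}[Goldie {\cite[Theorem~4.1]{Gol}}]\label{p:goldie}
Let $A,Z>0$, $\E Z^\alpha=1$, $\E[Z^\alpha\log^+Z]<\infty$ and $\E A^\alpha<\infty$, and suppose that $\log Z$ is not lattice. Then $\hat g(\alpha)$ is finite and $s^\alpha\Pb(Y>s)\to\hat g(\alpha)/(\alpha m)$ as $s\to\infty$.
\end{pro}

\section{Properties of $\Delta_n$}\label{delta}

Let $e$ be the first basis vector of $\bbR^{1+d}$, and let $\bar Y_q=(1,\eps Y_q)$. For $p\le q+1$ define a number $P_{p,q}$, a vector $V_{p,q}$ and their pairing with the inverse dynamics by
\[
M_q\cdots M_p\,e=(P_{p,q},\,\eps V_{p,q}),\qquad
\Xi_{p,q}=\bar Y_q^TM_q\cdots M_p\,e=P_{p,q}+t\la V_{p,q},Y_q\ra.
\]
An empty product is the identity, so $P_{p,p-1}=\Xi_{p,p-1}=1$. Multiplying out gives
\begin{equation}\label{eq:PV}
V_{p,q}=\sum_{i=p}^qP_{p,i-1}\,Z_q\cdots Z_{i+1}b_i,\qquad
P_{p,q}=1+t\sum_{p\le i<j\le q}w_{ij}\,P_{p,i-1},
\end{equation}
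where $w_{ij}=\la a_j,Z_{j-1}\cdots Z_{i+1}b_i\ra$. Thus $P_{p,q}$ is a polynomial in $t$ with nonnegative coefficients. For $t>0$ it is at least $1$ and does not decrease with $q$.

Put $\delta_q=\la b_q,Y_q\ra=\sum_{j>q}w_{qj}$, so that $\delta_0=\delta$. The recursion for $Y$ says that $\bar Y$ is almost invariant under the action on rows:
\begin{equation}\label{eq:dual}
\bar Y_q^TM_q=\bar Y_{q-1}^T+t\delta_q\,e^T.
\end{equation}
Consequently $\Xi_{p,q}=\Xi_{p,q-1}+t\delta_qP_{p,q-1}$.

For $n\ge0$ and $i\le-1$ set
\[
\omega_i=\la Z_{-1}\cdots Z_{i+1}b_i,Y_{-1}\ra=\sum_{j\ge0}w_{ij},\qquad
u_n=\sum_{i=-n}^{-1}\omega_i,\qquad
\tilde u_n=\sum_{i=-n}^{-1}\frac{P_{-n,i-1}}{P_{-n,-1}}\,\omega_i.
\]
Then $u_n$ increases to $u$, and $\Xi_{-n,-1}=P_{-n,-1}(1+t\tilde u_n)$ by~\eqref{eq:PV}. We will compare the two quantities
\[
\Delta_n=\log\frac{\Xi_{-n,0}}{\Xi_{-n,-1}}=\log\frac{1+t(\tilde u_n+\delta)}{1+t\tilde u_n},
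\qquad
\Delta^0_n=\log\frac{1+t(u_n+\delta)}{1+tu_n}.
\]
For $t>0$ both lie between $0$ and $\log(1+t\delta)$. We first check that they approximate $L$ and $\Lambda$ uniformly in $t$.

\begin{pro}\label{p:local}
There is $t_0\in(0,1)$ such that, for $0<t\le t_0$ and $n\ge0$,
\[
|L(t)-\E\Delta_n|+|\Lambda(t)-\E\Delta_n^0|\le Ce^{-cn}.
\]
\end{pro}

\begin{proof}
Fix $s=\min(1,\alpha/3)$. We will use the inequality $\log(1+x)\le x^s/s$. We have
\[
0\le\Delta_n^0-\log\frac{1+t(u+\delta)}{1+tu}\le\log\big(1+t(u-u_n)\big),
\]
and $u-u_n=\la Z_{-1}\cdots Z_{-n}X_{-n-1},Y_{-1}\ra$. Lemma~\ref{l:mom} now gives the estimate for $\Lambda$.

Let $\Pi_n=M_{-1}\cdots M_{-n}$. We claim that $\E\|\wedge^2\Pi_n\|^s\le Ce^{-cn}$ for small $t$. At $t=0$ we have $\|\wedge^2\Pi_k\|\le\|Z_{-1}\cdots Z_{-k}\|+\|Z_{-1}\cdots Z_{-k}\|^2$. Since $2s<\alpha$, there is $k$ with $\E\|\wedge^2\Pi_k\|^s<1/2$ at $t=0$. By dominated convergence this persists for $t\le t_0$, and the claim follows by submultiplicativity.

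Next,
\[
\Delta_{n+1}-\Delta_n=\log\frac{\Xi_{-n-1,0}\;\Xi_{-n,-1}}{\Xi_{-n-1,-1}\;\Xi_{-n,0}}.
\]
By~\eqref{eq:dual}, the four numbers on the right are obtained by pairing $\Pi_n$ with the rows $\bar Y_{-1}$, $\bar Y_{-1}+t\delta e$ and with the columns $e$, $(1,\eps b_{-n-1})$. The difference between the numerator and the denominator is, up to sign, the determinant of this $2\times2$ array. Its modulus is therefore at most
\[
t\delta\,\eps|Y_{-1}|\cdot\|\wedge^2\Pi_n\|\cdot\eps|b_{-n-1}|.
\]
The numerator and the denominator are both at least $1$, so
\[
|\Delta_{n+1}-\Delta_n|\le s^{-1}\,(\delta|Y_{-1}|)^s\,\|\wedge^2\Pi_n\|^s\,|b_{-n-1}|^s.
\]
The three random factors are independent, and the first is integrable by the Cauchy--Schwarz inequality. Hence $\E\Delta_n$ converges exponentially fast, uniformly in $t\le t_0$.

It remains to identify the limit. By stationarity, $\sum_{k=0}^{n}\E\Delta_k=\E\log\Xi_{0,n}$. Now $\Xi_{0,n}=\bar Y_n^TM_n\cdots M_1\,(1,\eps b_0)$. Both boundary vectors have positive coordinates, and their laws do not depend on $n$. So $\log\Xi_{0,n}-\log\|M_n\cdots M_1\|$ is tight, and $\frac1n\log\Xi_{0,n}\to L(t)$ in probability. The bound $0\le\log\Xi_{0,n}\le\sum_{q=0}^n\log(1+t\delta_q)$ gives uniform integrability, so the expectations converge to $L(t)$ as well.
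\end{proof}

Each of $\E\Delta_n$ and $\E\Delta_n^0$ can be expanded only as far as the moments of the steps allow. The point of the next proposition is that their difference can be expanded further, because it is controlled by a product of two \emph{independent} variables.

\begin{pro}\label{p:taylor}
Let $0<\beta<\alpha$, $\theta=\min(1,\beta)$ and $\sigma=\beta+\theta$. There are polynomials $Q_n$ of degree less than $\sigma$, divisible by $t^3$, such that for all $t>0$
\[
\big|\E(\Delta_n-\Delta_n^0)-Q_n(t)\big|\le C(n+1)^C\,t^\sigma.
\]
\end{pro}

\begin{proof}
Abbreviate $P_q=P_{-n,q}$, and put
\[
W=\sum_{-n\le i<j\le-1}w_{ij},\qquad U=W+u_n+\delta=\sum_{i=-n}^0\delta_i.
\]
Note that $W$ and $\delta$ are independent, and that $\E W^\beta\le\E U^\beta\le C(n+1)^C$. A direct computation gives
\begin{equation}\label{eq:G}
G(t):=\Delta_n-\Delta_n^0=\log\left(1+\frac{t^2\delta\,(u_n-\tilde u_n)}{(1+t\tilde u_n)\,(1+t(u_n+\delta))}\right).
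\end{equation}

For $t>0$, formula~\eqref{eq:PV} gives $P_{-1}-1\le tWP_{-1}$. Hence $0\le1-P_{i-1}/P_{-1}\le tW$ for $-n\le i\le-1$, and $0\le u_n-\tilde u_n\le tWu_n$. Therefore
\begin{equation}\label{eq:real}
0\le G(t)\le\log(1+t^2\delta W).
\end{equation}

Now let $t$ be complex, with $|t|\le1/(10U)$. For $q\le-1$,
\[
|P_q(t)-1|\le P_{-1}(|t|)-1\le\frac{|t|W}{1-|t|W}\le\frac{10}{9}|t|W\le\frac19.
\]
So $|u_n-\tilde u_n|\le3|t|Wu_n$, and the fraction in~\eqref{eq:G} has modulus at most $4|t|^3\delta WU$. Thus $G$ is holomorphic in this disc, vanishes to order at least three at $0$, and is bounded by $\delta W/U^2$. By Cauchy's inequalities,
\begin{equation}\label{eq:cauchy}
G(t)=\sum_{k\ge3}G_kt^k,\qquad |G_k|\le10^k\,\delta W\,U^{k-2}.
\end{equation}

Return to $t>0$, and write $x=tU$ and $v=t^2\delta W\le x^2$. We claim that
\begin{equation}\label{eq:rem}
\Big|G(t)-\sum_{k<\sigma}G_kt^k\Big|\le C\,v^\theta x^{\sigma-2\theta}.
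\end{equation}
Since $v\le v^\theta x^{2-2\theta}$, we have $|G_k|t^k\le10^kv^\theta x^{k-2\theta}$. If $x\le1/20$, we sum this bound over $k\ge\sigma$. If $x>1/20$, we sum it over $k<\sigma$ and add the bound $G(t)\le v^\theta/\theta$ from~\eqref{eq:real}, using $\sigma-2\theta\ge0$. In both cases we obtain~\eqref{eq:rem}.

By H\"older's inequality and independence, the right side of~\eqref{eq:rem} has expectation
\[
Ct^\sigma\,\E\big[(\delta W)^\theta U^{\beta-\theta}\big]
\le Ct^\sigma\big(\E\delta^\beta\,\E W^\beta\big)^{\theta/\beta}\big(\E U^\beta\big)^{1-\theta/\beta}
\le C(n+1)^Ct^\sigma.
\]
In particular, $\sum_{k<\sigma}G_kt^k$ is integrable for every $t>0$, and hence so are its coefficients. We take $Q_n(t)=\sum_{k<\sigma}t^k\,\E G_k$.
\end{proof}

\section{Proof of Theorem~\ref{th:comp}}\label{comp}

Fix $\beta<\alpha$, and let $\sigma$ and $Q_n$ be as in Proposition~\ref{p:taylor}. Together with Proposition~\ref{p:local}, it gives
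\begin{equation}\label{eq:both}
|L(t)-\Lambda(t)-Q_n(t)|\le Ce^{-c_0n}+C(n+1)^Ct^\sigma,\qquad 0<t\le t_0,
\end{equation}
for some $c_0>0$. Put $\tau_n=t_0e^{-c_0n/\sigma}$. Applying~\eqref{eq:both} with $n$ and with $n+1$, we get
\[
|Q_{n+1}(t)-Q_n(t)|\le C(n+1)^C\tau_n^\sigma,\qquad 0<t\le\tau_n.
\]
All norms on the polynomials of degree less than $\sigma$ are equivalent. After rescaling by $\tau_n$, this shows that the coefficient of $t^k$ in $Q_{n+1}-Q_n$ is at most $C(n+1)^C\tau_n^{\sigma-k}$ in modulus.

Since $k<\sigma$, these bounds decay exponentially in $n$. So $Q_n$ converges to a polynomial $Q$, and the coefficients of $Q-Q_n$ obey bounds of the same form. Given $t\le t_0$, choose $n$ with $\tau_{n+1}<t\le\tau_n$. Then $n\le C\log(1/t)$, and~\eqref{eq:both} yields
\[
|L(t)-\Lambda(t)-Q(t)|\le C(n+1)^Ct^\sigma\le Ct^\sigma\log^C(1/t).
\]
As $\beta$ increases to $\alpha$, the exponent $\sigma$ increases to $\sigma_*$. Once $\sigma$ exceeds every integer below $\sigma_*$, the polynomial $Q$ no longer depends on $\beta$, by uniqueness of asymptotic expansions. The theorem follows. \qed

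\section{Proof of Theorems~\ref{th:DH} and~\ref{th:dim}}\label{leading}

Since $\sigma_*>\alpha$, Theorem~\ref{th:comp} reduces Theorem~\ref{th:dim} to the same expansion for $\Lambda$. Terms of $Q$ of degree at least $\alpha$ are absorbed by the error in~\eqref{eq:main}.

Let $K$ be the largest integer strictly below $\alpha$, and set
\[
\chi(s)=\frac{s^K}{1+s},\qquad \phi(s)=\int_0^s\chi.
\]
Then $\log(1+s)=\sum_{k=1}^K(-1)^{k+1}s^k/k+(-1)^K\phi(s)$. As $u$ and $\delta$ have finite moments of order $K$,
\begin{equation}\label{eq:split}
\Lambda(t)=\sum_{k=1}^K\frac{(-1)^{k+1}}{k}\,t^k\,\E\big[(u+\delta)^k-u^k\big]
+(-1)^K\,\E\big[\phi(t(u+\delta))-\phi(tu)\big].
\end{equation}
Define $\rho(t)=t^\alpha$ and $\kappa=\pi/|\sin\pi\alpha|$ if $\alpha\notin\bbN$. Define $\rho(t)=t^\alpha\log(1/t)$ and $\kappa=1$ if $\alpha\in\bbN$.

\begin{Lem}\label{l:abel}
Let $T\ge0$ be a random variable such that $s^\alpha\Pb(T>s)$ has a finite limit $r$ as $s\to\infty$. Then $\E\phi(tT)/\rho(t)\to\kappa r$ as $t\to0$. Moreover,
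\[
\E\phi(tRT)\le CR^\alpha\rho(t)\qquad\text{for all } R\ge1,\ 0<t\le1/2.
\]
\end{Lem}

\begin{proof}
We have $\E\phi(tT)=\int_0^\infty\chi(s)\,\Pb(T>s/t)\,ds$ and $\Pb(T>s/t)\le C(t/s)^\alpha$. If $\alpha\notin\bbN$, then $\int_0^\infty\chi(s)s^{-\alpha}ds=\kappa$. This gives the bound, and the limit follows by dominated convergence.

If $\alpha\in\bbN$, the integral over $(0,t)$ is at most $t^\alpha$, and
\[
\int_t^\infty\chi(s)s^{-\alpha}ds=\int_t^\infty\frac{ds}{s(1+s)}=\log(1+1/t).
\]
Hence $\E\phi(tT)\le Ct^\alpha(1+\log(1+1/t))$ for all $t>0$, which gives the bound. For any fixed $R$, the range $s<Rt$ contributes only $O(t^\alpha)$. On the remaining range $\Pb(T>s/t)$ is as close as we wish to $r(t/s)^\alpha$, relative to $(t/s)^\alpha$, if $R$ is large. This gives the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dim}]
Denote by $\E_Y$ the expectation over $Y$, with $X$ and $(a,b,Z)$ fixed, and consider
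\[
D_t=\frac1{\rho(t)}\,\E_Y\big[\phi(t(u+\delta))-\phi(tu)\big]\ge0.
\]
Recall that $u=\la a,X\ra+\la ZX,Y\ra$ and $u+\delta=\la a,X\ra+\la b+ZX,Y\ra$. Adding a constant does not change the limit in~\eqref{eq:K}. So Lemma~\ref{l:abel} gives, almost surely,
\[
D_t\longrightarrow\kappa\,\big(r(b+ZX)-r(ZX)\big).
\]

We now dominate $D_t$ for small $t$. Let $T=1+\la(1,\dots,1),Y\ra\ge1+|Y|$; this variable satisfies the assumption of Lemma~\ref{l:abel}. If $\alpha\le1$, then $\phi$ is concave, so
\[
\phi(t(u+\delta))-\phi(tu)\le\phi(t\delta)\le\phi\big(t(1+|b|)T\big).
\]
Thus $D_t\le C(1+|b|)^\alpha$, which is integrable.

If $\alpha>1$, then $\chi$ is increasing, and so $s\chi(s)\le\phi(2s)$. Put
\[
R=(1+|a|+|b|+\|Z\|)(1+|X|),
\]
so that $u+\delta\le RT$ and $\delta\le|b|T$. Then
\[
\phi(t(u+\delta))-\phi(tu)\le t|b|T\,\chi(tRT)\le\frac{|b|}{R}\,\phi(2tRT).
\]
Hence $D_t\le C|b|R^{\alpha-1}\le C(1+|a|+|b|+\|Z\|)^\alpha(1+|X|)^{\alpha-1}$. This is integrable, by independence and Lemma~\ref{l:mom}.

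Therefore $C_*<\infty$ and $\E D_t\to\kappa C_*$. The factor $(-1)^K\kappa$ equals $\pi/\sin\pi\alpha$ for $\alpha\notin\bbN$ and $(-1)^{\alpha+1}$ for $\alpha\in\bbN$, so~\eqref{eq:split} gives the expansion.

Finally, $r$ is nondecreasing in each coordinate and homogeneous of degree $\alpha$. Since $b$ has positive coordinates, $ZX\le(1-\eta)(b+ZX)$ coordinatewise for some random $\eta>0$. So $r(ZX)<r(b+ZX)$ almost surely, and $C_*>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:DH}]
By Proposition~\ref{p:goldie}, hypothesis~\eqref{eq:K} holds with $r(x)=x^\alpha\hat g(\alpha)/(\alpha m)$, and $\hat g(\alpha)>0$ because $A>0$. Then $\E[r(B+ZX)-r(ZX)]=g(\alpha)\hat g(\alpha)/(\alpha m)$, and Theorem~\ref{th:dim} applies.
\end{proof}

\section{Proof of Theorem~\ref{th:full}}\label{mellin}

In this section $d=1$, so $u=AX+ZXY$ and $\delta=BY$. Fix $0<c_0<\min(1,\alpha)$. For $y>0$ we have the classical formula
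\[
\log(1+y)=\frac1{2\pi i}\int_{\re z=c_0}\frac{\pi\,y^z}{z\sin\pi z}\,dz.
\]
By Fubini's theorem,
\begin{equation}\label{eq:inv}
\Lambda(t)=\frac1{2\pi i}\int_{\re z=c_0}\frac{\pi\,t^z}{z\sin\pi z}\,\mathcal M(z)\,dz,
\qquad \mathcal M(z)=\E\big[(u+\delta)^z-u^z\big].
\end{equation}
We will move the line of integration to the right. Write $F(z)=1-\E Z^z$. This function has no zeros in $0<\re z<\alpha$, because $|\E Z^z|\le\E Z^{\re z}<1$ there.

\begin{pro}\label{p:cont}
For $0<\re z<\alpha$,
\[
\mathcal M(z)=\frac{g(z)\,\hat g(z)}{F(z)}+\mathcal R(z).
\]
The functions $g$, $\hat g$ and $\mathcal R$ are holomorphic for $0<\re z<\gamma$, and are $O((1+|z|)^2)$ on every closed substrip.
\end{pro}

\begin{proof}
Let $\xi=\re z\in(0,\gamma)$ and $\theta=\min(1,\xi/2)$. Since $\xi<\sigma_*$, we have $\xi-\theta<\alpha$. The constants below are locally uniform in $\xi$. For $y,p>0$,
\begin{equation}\label{eq:d1}
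|(y+p)^z-y^z|\le\frac{|z|}{\xi}\big((y+p)^\xi-y^\xi\big)\le C|z|\,p^\theta(y+p)^{\xi-\theta}.
\end{equation}
For $y,p,q>0$ and $S=y+p+q$, we also have
\begin{equation}\label{eq:d2}
\big|S^z-(y+p)^z-(y+q)^z+y^z\big|\le C(1+|z|)^2\,p^\theta q^\theta S^{\xi-2\theta}.
\end{equation}
Indeed, if $y\ge S/3$, the second derivative of $y^z$ bounds the left side by $C(1+|z|)^2pq\,S^{\xi-2}$. Otherwise we may assume that $q\ge S/3$, and we apply~\eqref{eq:d1} twice, at $y$ and at $y+q$.

By~\eqref{eq:d1}, the variable whose expectation is $g(z)$ is bounded by
\[
C|z|\,(B+Z)^\xi(1+X)^{\xi-\theta},
\]
which is integrable. The same argument applies to $\hat g$. Let $\mathcal R(z)$ be the expectation of the second difference in~\eqref{eq:d2}, with $y=ZXY$, $p=AX$ and $q=BY$. This second difference is bounded by
\[
C(1+|z|)^2\,(A+B+Z)^\xi(1+X)^{\xi-\theta}(1+Y)^{\xi-\theta},
\]
which is integrable too. Holomorphy and the growth bounds follow.

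For $\xi<\alpha$, independence gives
\[
\mathcal M(z)-\mathcal R(z)=\E\big[(ZXY+BY)^z-(ZXY)^z\big]=g(z)\,\E Y^z.
\]
Finally, stationarity of $Y$ gives $\E Y^z=\hat g(z)+\E Z^z\,\E Y^z$, that is, $\E Y^z=\hat g(z)/F(z)$.
\end{proof}

No regularity of the law of $Z$ is needed to control $1/F$, since the kernel in~\eqref{eq:inv} decays exponentially and a polynomial bound suffices.

\begin{Lem}\label{l:zeros}
For almost every $\sigma\in(\alpha,\gamma)$, the function $1/F$ is finite and has at most polynomial growth on the line $\re z=\sigma$. It is also bounded on the segments $[c_0,\sigma]\pm iT_j$, for some sequence $T_j\to\infty$.
\end{Lem}

\begin{proof}
The function $F$ is bounded on the strip $0<\re z<\gamma$, and $|F|\ge1-\E Z^{c_0}>0$ on the line $\re z=c_0$. For real $y$, map the rectangle $\{0<\re z<\gamma,\ |\im z-y|<2\}$ conformally onto the unit disc, sending $c_0+iy$ to $0$. We take these maps to be translates of one another.

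By Jensen's formula, the number of zeros of $F$ in any fixed smaller disc is bounded uniformly in $y$. In particular, for each $\gamma_2<\gamma$ the set $\mathcal S$ of zeros with $0<\re s\le\gamma_2$ has a bounded number of points per unit height.

Fix $\gamma_1\in(\alpha,\gamma)$, and take a smaller disc that contains the image of $[c_0,\gamma_1]+iy$ in its interior. Divide $F$ by the Blaschke product of its zeros in that disc, and apply Harnack's inequality to the logarithm of the modulus of the quotient. For suitable $N$ and $\gamma_2\in(\gamma_1,\gamma)$, we obtain
\[
|F(z)|\ge c\,\min\big(1,\operatorname{dist}(z,\mathcal S)\big)^N,\qquad c_0\le\re z\le\gamma_1.
\]

The series $\sum_{s\in\mathcal S}(1+|\im s|)^{-2}$ converges. By the Borel--Cantelli lemma, for almost every $\sigma\in(\alpha,\gamma_1)$ there is $c_\sigma>0$ such that $|\re s-\sigma|\ge c_\sigma(1+|\im s|)^{-2}$ for all $s\in\mathcal S$. This gives the first claim. For the second, choose $T_j\in[j,j+1]$ at distance at least $c$ from all the numbers $|\im s|$, $s\in\mathcal S$. It remains to let $\gamma_1$ increase to $\gamma$.
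\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:full}]
Take a non-integer $\sigma$ given by Lemma~\ref{l:zeros}. Apply the residue theorem to the integrand of~\eqref{eq:inv}, continued by Proposition~\ref{p:cont}, on the rectangles $[c_0,\sigma]\times[-T_j,T_j]$. The horizontal sides contribute $o(1)$ as $j\to\infty$, and the line $\re z=\sigma$ contributes $O(t^\sigma)$.

The term $\mathcal R$ produces only simple poles at integers, whose residues form a polynomial in $t$. The same is true of the term $g\hat g/F$ at the integers where $F\ne0$. The remaining residues are those in~\eqref{eq:full}. This proves~\eqref{eq:full} for $\Lambda$, and Theorem~\ref{th:comp} transfers it to $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A point $\alpha+iy$ is a zero of $F$ if and only if $y\log Z\in2\pi\bbZ$ almost surely. At such a zero $s$ we have $F'(s)=-m$, so its contribution to~\eqref{eq:full} is
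\[
\frac{\pi\,g(s)\,\hat g(s)}{m\,s\sin\pi s}\;t^s.
\]
If $Z$ has a density, the only such zero is $\alpha$. By the Riemann--Lebesgue lemma, $F$ then has finitely many zeros in each closed substrip. In the lattice case, the zeros on the line $\re z=\alpha$ are the points $s_k$, and $F$ has period $2\pi i/\lambda$.

In both cases $F$ has no zeros with $\alpha<\re z\le\sigma$ once $\sigma$ is close to $\alpha$, and Theorem~\ref{th:full} gives the result. The Fourier coefficients of $H$ decay exponentially, so $H$ is analytic.
\end{proof}

\section{An oscillating amplitude}\label{example}

We finish by showing that the oscillations in Corollary~\ref{cor} do occur for the Ising chain in a two-valued field. Fix $0<p<1/2$, and consider the matrices~\eqref{eq:DH} with
\[
\Pb(Z=e^{\lambda})=p,\qquad \Pb(Z=e^{-\lambda})=1-p.
\]
Here $e^{\alpha\lambda}=(1-p)/p$, so $\alpha\in(0,1)$ for large $\lambda$.

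\begin{pro}
For all sufficiently large $\lambda$, the function $H$ is not constant. In particular, $L(t)/t^\alpha$ has no limit as $t\to0$.
\end{pro}

\begin{proof}
Since $\E Z^{s_1}=1$, we have $g(s_1)=\hat g(s_1)=\E[(1+X)^{s_1}-X^{s_1}]$. It suffices to show that this number is not zero.

Write $X=\sum_{n\ge1}e^{\lambda S_n}$, where $S_n$ is a $\pm1$ random walk with negative drift, whose law does not depend on $\lambda$. Let $S^*=\max_{n\ge1}S_n\ge-1$. As $\lambda\to\infty$, the ratio $X/e^{\lambda S^*}$ converges almost surely to the number of times the maximum is attained. Moreover $s_1\to0$, while $e^{\lambda s_1}=(1-p)/p$ stays fixed. Hence, almost surely,
\[
X^{s_1}\to\Big(\frac{1-p}{p}\Big)^{S^*},\qquad
(1+X)^{s_1}\to\Big(\frac{1-p}{p}\Big)^{\max(S^*,0)}.
\]
We have $|(1+X)^s-X^s|\le3$ whenever $|s|\le1$ and $\re s\ge0$. By dominated convergence,
\[
g(s_1)\longrightarrow\Pb(S^*=-1)\Big(1-\frac{p}{1-p}\Big)>0.
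\]
So the first Fourier coefficient of $H$ is nonzero for large $\lambda$. Since $\alpha<1$ and $L(t)\to0$, the polynomial in Corollary~\ref{cor} is $o(t^\alpha)$, and the last claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDM} {\sc D.~Buraczewski, E.~Damek, T.~Mikosch}, \emph{Stochastic Models with Power-Law Tails. The Equation $X=AX+B$}, Springer, 2016.

\bibitem{CLNP} {\sc C.~de Calan, J.~M.~Luck, Th.~M.~Nieuwenhuizen, D.~Petritis}, On the distribution of a random variable occurring in 1D disordered systems, \emph{J. Phys. A} \textbf{18} (1985), 501--523.

\bibitem{CGG} {\sc F.~Comets, G.~Giacomin, R.~L.~Greenblatt}, Continuum limit of random matrix products in statistical mechanics of disordered systems, \emph{Comm. Math. Phys.} \textbf{369} (2019), 171--219.

\bibitem{DKNP} {\sc B.~Deroin, V.~Kleptsyn, A.~Navas, K.~Parwani}, Symmetric random walks on $\mathrm{Homeo}^+(\bbR)$, \emph{Ann. Probab.} \textbf{41} (2013), 2066--2089.

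\bibitem{DH} {\sc B.~Derrida, H.~J.~Hilhorst}, Singular behaviour of certain infinite products of random $2\times2$ matrices, \emph{J. Phys. A} \textbf{16} (1983), 2641--2654.

\bibitem{ESZ} {\sc N.~Enriquez, C.~Sabot, O.~Zindy}, Limit laws for transient random walks in random environment on $\bbZ$, \emph{Ann. Inst. Fourier} \textbf{59} (2009), 2469--2508.

\bibitem{FK} {\sc H.~Furstenberg, H.~Kesten}, Products of random matrices, \emph{Ann. Math. Statist.} \textbf{31} (1960), 457--469.

\bibitem{GGG} {\sc G.~Genovese, G.~Giacomin, R.~L.~Greenblatt}, Singular behavior of the leading Lyapunov exponent of a product of random $2\times2$ matrices, \emph{Comm. Math. Phys.} \textbf{351} (2017), 923--958.

\bibitem{Gol} {\sc C.~M.~Goldie}, Implicit renewal theory and tails of solutions of random equations, \emph{Ann. Appl. Probab.} \textbf{1} (1991), 126--166.

\bibitem{Gor} {\sc A.~Gordenko}, Random dynamical systems on a real line, arXiv:2009.14686.

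\bibitem{Hav} {\sc B.~Havret}, Regular expansion for the characteristic exponent of a product of $2\times2$ random matrices, \emph{Math. Phys. Anal. Geom.} \textbf{22} (2019), article 15.

\bibitem{Kes} {\sc H.~Kesten}, Random difference equations and renewal theory for products of random matrices, \emph{Acta Math.} \textbf{131} (1973), 207--248.

\bibitem{NL} {\sc Th.~M.~Nieuwenhuizen, J.~M.~Luck}, Exactly soluble random field Ising models in one dimension, \emph{J. Phys. A} \textbf{19} (1986), 1207--1227.

\bibitem{Sie} {\sc D.~Siegmund}, The equivalence of absorbing and reflecting barrier problems for stochastically monotone Markov processes, \emph{Ann. Probab.} \textbf{4} (1976), 914--924.

\end{thebibliography}
\end{document}
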